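\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}

\newcommand{\I}[1]{{\bf 1}{\left\{#1\right\}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Relaxation time of the $N$-BBM]{Relaxation time and loss of memory for branching Brownian motion with selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $N$-BBM, in which $N$ Brownian particles on the line branch at rate one and the leftmost particle is removed at every branching. Seen from its leftmost particle, the system converges exponentially fast in total variation to a stationary law. We prove that the exponential rate is asymptotic to $3\pi^2/\log^2N$, the value predicted by the F-KPP equation with a cut-off. The proof rests on an infinitesimal form of the monotonicity of spacings. It also gives a Wasserstein contraction at the same rate, bounds on the mixing time, and the extension to all initial conditions of Maillard's L\'evy limit for the position of the front.
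\end{abstract}

\maketitle

\section{Introduction}

The F-KPP equation with a cut-off,
\begin{equation}\label{cutoff}
\partial_t u=\partial_x^2u+u(1-u)\I{u\ge 1/N},\qquad x\in\R,\ t>0,
\end{equation}
was proposed by Brunet and Derrida \cite{BD} as a deterministic description of a front made of $N$ particles. Its traveling wave has a leading edge of length close to $\log N$. On this edge, in the frame of speed $2$, the function $e^xu$ approximately solves the heat equation with zero boundary values. The first eigenvalue, $\pi^2/\log^2N$, is the Brunet--Derrida shift in the velocity. The distance to the second eigenvalue should govern the return to equilibrium. Indeed, Panja and van Saarloos \cite{PvS} found by a linear stability analysis that the slowest perturbation of the wave decays at rate $3\pi^2/\log^2N$. A relaxation time of order $\log^2N$ is also one of the premises of the theory of fluctuating fronts of Brunet, Derrida, Mueller and Munier \cite{BDMM}.

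The basic microscopic model for these predictions is branching Brownian motion with selection of the $N$ rightmost particles, or $N$-BBM. B\'erard and Gou\'er\'e \cite{BG} proved the shift in the velocity for its discrete time analogue. Maillard \cite{M} showed that, from one particular initial law, the position of the front converges to a L\'evy process on the time scale $\log^3N$. The hydrodynamic limit is a free boundary problem \cite{DFPS,BBP}, and Berestycki and Tough \cite{BT} proved that the stationary profile converges to its minimal traveling wave. See \cite{Me} for recent extensions to other selection rules.

Much less is known about the approach to equilibrium. For fixed $N$, convergence in total variation was proved for related systems in \cite{DR,GJM}, and for the $N$-BBM, with an exponential rate, in \cite[Theorem 1.1]{BT}. That rate comes from a Doeblin condition, through an event whose probability is at most exponentially small in $N$. We are not aware of any earlier bound on the relaxation time that is polynomial in $\log N$, nor of any lower bound on it. Relatedly, Maillard \cite[Section 1.3]{M} expected his theorem to hold for every initial condition, up to a random shift, and left this open.

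In this article we determine the relaxation time: the $N$-BBM converges to equilibrium at rate $(3\pi^2+o(1))/\log^2N$. We also show that it contracts at this rate from all initial conditions, and we deduce the extension of Maillard's theorem.

The starting point is an idea of Groisman, Jonckheere and Mart\'inez \cite[Section 4]{GJM}, which in turn builds on \cite{BCDFLS}. For a system with pairwise selection, they observed that the dynamics preserves the coordinatewise order of the spacings, and that the velocity is the mean of a positive combination of the spacings. These two facts let them pass from a hydrodynamic limit on a finite time interval to the stationary regime. We differentiate both facts with respect to the initial spacings. The first one becomes the positivity of a semigroup, which describes a mark that moves among the spacings until it is lost. The relaxation rate is the rate at which the mark is lost. The second one shows that the mark cannot linger among the leftmost particles. A hydrodynamic limit on the time scale $\log^2N$ then identifies the rate.

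Three other ingredients are borrowed. The comparison with branching Brownian motion killed outside a strip comes from \cite{BBS,M}. The transposition in Lemma \ref{positive} is the classical argument of total positivity \cite{K}. Commuting a gradient with a Markov semigroup is a standard route to Wasserstein contraction, see for instance \cite{CJ}, and \cite{BB} for reflected Brownian motions.

Section \ref{sec:model} contains the definitions and the statements. In Section \ref{sec:mono} we construct the marked spacing and relate its survival to ergodicity. Section \ref{sec:hydro} is devoted to the hydrodynamic estimates, and Section \ref{sec:relax} to the proofs of the main results.

\section{Model and main results}\label{sec:model}

There are $N\ge2$ particles on the real line, which move as independent Brownian motions. Each of them splits into two at rate one, and at that instant the leftmost particle is removed. All Brownian motions in this article have generator $\partial_x^2$. Using standard ones would only dilate space and would change none of the rates below.

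We record the ordered positions, so the state $\xi_t$ belongs to
\[
\X=\{\xi\in\R^N:\ \xi[1]\le\dots\le\xi[N]\}.
\]
When the particle of rank $k$ branches, $\xi$ is replaced by
\[
\theta_k(\xi)=(\xi[2],\dots,\xi[k],\xi[k],\dots,\xi[N]),\qquad \theta_1(\xi)=\xi .
\]
The \emph{spacings} $\eta_t(k)=\xi_t[k+1]-\xi_t[k]$, $1\le k<N$, form a Markov process in $\R_+^{N-1}$, whose semigroup we call $P_t$. By \cite[Theorem 1.1]{BT}, it has a unique stationary law $\nu^N$, and
\[
d_N(t):=\sup_\eta\|P_t(\eta,\cdot)-\nu^N\|_{TV}
\]
tends to zero exponentially fast.

\bigskip
\noindent{\bf Notation.}
Throughout, $L=\log N$. We write $|\cdot|$ for the $\ell^1$ norm, so that $|\eta_t|$ is the diameter of the cloud. Lipschitz constants $\Lip(F)$ and the Wasserstein distance $\mathcal W_1$ refer to this norm, and $\osc(F)=\sup F-\inf F$. Translation invariant functions of $\xi$ are identified with functions of $\eta$. The letters $C,c$ denote positive constants that do not depend on $N$. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$, uniformly in the parameters under consideration. The symbol $o_P(1)$ is used with the same uniformity.

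\subsection{Relaxation time}
The function $\bar d_N(t)=\sup_{\eta,\eta'}\|P_t(\eta,\cdot)-P_t(\eta',\cdot)\|_{TV}$ is submultiplicative, and $d_N\le\bar d_N\le2d_N$. Hence the limit
\[
\lambda_N:=-\lim_{t\to\infty}\frac1t\log d_N(t)
\]
exists. It is the spectral gap of $P_t$ on bounded functions, and $1/\lambda_N$ is the \emph{relaxation time}.

\begin{theorem}\label{main}
The relaxation rate of the $N$-BBM satisfies
\[
\lim_{N\to\infty}\lambda_N\log^2N=3\pi^2 .
\]
\end{theorem}

\subsection{Loss of memory}
The next result gives estimates at finite times.

\begin{theorem}\label{finite}
Let $\varepsilon\in(0,1)$. There are $C$ and $N_0$ such that, for $N\ge N_0$ and $t\ge0$, the first two statements below hold.
\begin{enumerate}
\item For all $\eta,\eta'$,
\[
\mathcal W_1\big(P_t(\eta,\cdot),P_t(\eta',\cdot)\big)\le Ce^{-(3\pi^2-\varepsilon)t/\log^2N}\,|\eta-\eta'| .
\]
\item $d_N(t)\le CN\log N\;e^{-(3\pi^2-\varepsilon)t/\log^2N}$.
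\item On the other hand, as $N\to\infty$,
\[
d_N\Big(\frac{1-\varepsilon}{3\pi^2}\log^2N\,\log\log N\Big)\to1 .
\]
\end{enumerate}
\end{theorem}

{\bf Remark.} By (2) and (3), the total variation mixing time lies between
\[
\frac{1-o(1)}{3\pi^2}\log^2N\,\log\log N\qquad\text{and}\qquad\frac{1+o(1)}{3\pi^2}\log^3N .
\]
In particular it is much larger than the relaxation time. We expect the lower bound to be sharp, but we do not prove this.

\medskip
Fix $\alpha\in(0,1)$, put $b_N=L+3\log L$, and let
\[
Y^N_t=\xi_t[N+1-\lceil\alpha N\rceil]-2t\sqrt{1-\pi^2/b_N^2}.
\]
In our normalization, \cite[Theorem 1.1]{M} reads as follows. Suppose that the initial positions are independent, with density proportional to $\sin(\pi x/b_N)e^{-x}$ on $(0,b_N)$. Then the finite dimensional distributions of $(Y^N_{tL^3})_{t\ge0}$ converge to those of $(x_\alpha+\mathcal L_{2t})_{t\ge0}$. Here $x_\alpha$ is a constant and $\mathcal L$ is a L\'evy process with no Gaussian part, whose L\'evy measure is the image of $\pi^2x^{-2}\I{x>0}dx$ under $x\mapsto\log(1+x)$.

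\begin{corollary}\label{levy}
Let $t_N\ge\log^2N\,\log\log N$. For every sequence of initial conditions, the finite dimensional distributions of $(Y^N_{t_N+tL^3}-Y^N_{t_N})_{t\ge0}$ converge to those of $(\mathcal L_{2t})_{t\ge0}$. If $\eta_0$ has law $\nu^N$, the same holds with $t_N=0$.
\end{corollary}

\section{Monotonicity of the spacings}\label{sec:mono}

\subsection{Graphical construction}
Take a Poisson process $T_1<T_2<\cdots$ of rate $N$, marks $K_1,K_2,\dots$ uniform in $\{1,\dots,N\}$, and a vector $B$ of $N$ Brownian motions, all independent. Let $\sigma$ be the map that sorts a vector. With $T_0=0$, define
\begin{equation}\label{graphical}
\xi_t=\sigma(\xi_{T_n}+B_t-B_{T_n})\quad(T_n\le t<T_{n+1}),\qquad \xi_{T_{n+1}}=\theta_{K_{n+1}}(\xi_{T_{n+1}-}).
\end{equation}
The maps $\sigma$ and $\theta_k$ preserve the coordinatewise order and commute with translations, and $\theta_k(\xi)\ge\xi$. This has two consequences.
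\begin{enumerate}[(G1)]
\item For every $t$, the map $\xi_0\mapsto\xi_t$ is $1$-Lipschitz for the supremum norm.
\item $\xi_t$ dominates, rank by rank, $N$ independent Brownian motions started from $\xi_0$.
\end{enumerate}

The construction carries a genealogy. A Brownian step permutes the ranks. At a branching with mark $K$, the new rank $k$ descends from the old rank $k+1$ if $k<K$, and from the old rank $k$ otherwise. Let $a_{s,t}(k)$ be the rank at time $s$ of the ancestor of the particle with rank $k$ at time $t$, and let $a_t=a_{0,t}$. Given the past up to time $s$, the pair $(\xi_t,a_{s,t})$ has the law of $(\xi_{t-s},a_{t-s})$ started from $\xi_s$.

The same process, with its genealogy, can be realized inside a branching Brownian motion (BBM) started from $\xi_0$. The initial particles are \emph{alive}. When an alive particle branches, its children are alive, and then the leftmost alive particle is \emph{removed}. A removed particle and its descendants remain in the BBM but are not alive. The \emph{line} of a particle is the path of its ancestors.

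We use two elementary facts about a BBM started from one particle. The number of particles at time $s$ is geometric with mean $e^s$. So it is at most $n$ with probability at most $ne^{-s}$, and its second moment is at most $2e^{2s}$. Also, by the first moment,
\begin{equation}\label{displacement}
\PP(\text{some line moves farther than $v$ from its origin before time $s$})\le2e^{s-v^2/4s}.
\end{equation}

\begin{lemma}\label{diameter}
For every $\xi$ and $s>0$, we have $\PP_\xi(|\eta_s|>12s)\le3Ne^{-s}$.
\end{lemma}

\begin{proof}
Assume $\xi[N]=0$. Outside an event of probability $3Ne^{-s}$, no line of the BBM moves farther than $3s$ before time $s$, and the rightmost initial particle has more than $N$ descendants at time $s$. Then one of its descendants was removed before time $s$. At that moment all alive particles were in $[-3s,\infty)$. Hence at time $s$ they all lie in $[-9s,3s]$.
\end{proof}

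\subsection{The marked spacing}
Fix $1\le j<N$. We call \emph{red} the initial particles of rank larger than $j$ and their descendants, and we put
\[
h_t(k)=\PP_\xi(a_t(k)>j\mid\xi_t).
\]
For a bounded measurable function $g$ on $\X\times\{1,\dots,N-1\}$, define
\begin{equation}\label{S}
\begin{split}
S_tg(\xi,j)&=\EE_\xi\sum_{k=1}^{N-1}g(\xi_t,k)\big(\I{a_t(k+1)>j}-\I{a_t(k)>j}\big)\\
&=\EE_\xi\sum_{k=1}^{N-1}g(\xi_t,k)\big(h_t(k+1)-h_t(k)\big).
\end{split}
\end{equation}
The following lemma is the infinitesimal counterpart of \cite[Lemma 4.1]{GJM}.

\begin{lemma}\label{positive}
We have $S_{s+t}=S_sS_t$, and $h_t(k)$ is almost surely nondecreasing in $k$.
\end{lemma}

\begin{proof}
Formula \eqref{S} attaches an operator to any random step that produces, from a configuration, a new configuration and an ancestry map. Suppose that two steps, with ancestry maps $a$ and $a'$, are performed in succession with independent randomness. Writing $\zeta(i)=\I{a(i)>j}$, we have
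\[
\zeta(a'(k+1))-\zeta(a'(k))=\sum_{l=1}^{N-1}\big(\zeta(l+1)-\zeta(l)\big)\big(\I{a'(k+1)>l}-\I{a'(k)>l}\big).
\]
Conditioning on the first step, we see that the operator of the composite step is the product of the two operators. This gives the semigroup property.

The second claim says that $S_tg\ge0$ whenever $g\ge0$. Condition on the times and marks of the branchings. By the product rule, it is enough to consider a single step. For a branching step the ancestry map is nondecreasing, so the claim is clear.

Consider a Brownian step of duration $u$ from $x\in\X$. Given the final positions $y_1<\dots<y_N$, the ancestry map is a permutation $a$, chosen with probability proportional to $\exp(\sum_ky_kx[a(k)]/2u)$. If $a(k)>j\ge a(k+1)$, exchanging the values $a(k)$ and $a(k+1)$ multiplies this weight by
\[
\exp\big((y_{k+1}-y_k)(x[a(k)]-x[a(k+1)])/2u\big)\ge1 .
\]
So the event $\{a(k+1)>j\ge a(k)\}$ is at least as likely as $\{a(k)>j\ge a(k+1)\}$, which is the claim.
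\end{proof}

Therefore
\begin{equation}\label{subMarkov}
0\le S_tg(\xi,j)\le\EE_\xi\max_kg(\xi_t,k)\qquad\text{for }g\ge0 .
\end{equation}
Thus $S_t$ is a sub-Markov semigroup. It describes the system together with a mark, initially on the $j$-th spacing, which moves and may be lost. The mark survives up to time $t$ with probability
\[
S_t1(\xi,j)=\PP_\xi(a_t(N)>j)-\PP_\xi(a_t(1)>j).
\]
This is nonincreasing in $t$, and its supremum $\kappa(t):=\sup_{\xi,j}S_t1(\xi,j)$ is submultiplicative.

\begin{lemma}\label{derivative}
Let $F$ be $C^1$ with bounded gradient, and write $\nabla F(\eta,k)=\partial_kF(\eta)$. If $e_j$ is the $j$-th coordinate vector and $v>0$, then
\[
P_tF(\eta+ve_j)-P_tF(\eta)=\int_0^vS_t\nabla F(\eta+we_j,j)\,dw .
\]
\end{lemma}

\begin{proof}
Fix $\xi$ and $t>0$ in \eqref{graphical}. Almost surely, there is no tie at the end of any of the finitely many Brownian steps up to time $t$. Hence, for initial conditions $\xi'$ close enough to $\xi$, we have $\xi'_t[k]-\xi_t[k]=\xi'[a_t(k)]-\xi[a_t(k)]$. Increasing $\eta(j)$ by a small $w$ therefore changes $\eta_t(k)$ by $w(\I{a_t(k+1)>j}-\I{a_t(k)>j})$. By (G1) and dominated convergence, $w\mapsto P_tF(\eta+we_j)$ is Lipschitz, with right derivative $S_t\nabla F(\eta+we_j,j)$.
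\end{proof}

The barycenter of the system has drift $\sum_k\frac{N-k}N\eta_t(k)$. The derivative of this identity is the next lemma. From now on $U$ is a uniform rank, independent of everything else.

\begin{lemma}\label{speed}
For all $\xi$ and $j$, the function $t\mapsto\PP_\xi(a_t(U)>j)-\PP_\xi(a_t(1)>j)$ is nonnegative, and its integral over $[0,\infty)$ is at most one.
\end{lemma}

\begin{proof}
It is nonnegative by Lemma \ref{positive}. A branching of rank $K$ changes the number of red particles by $\I{a_{t-}(K)>j}-\I{a_{t-}(1)>j}$. So the function is the time derivative of the expected fraction of red particles, which stays in $[0,1]$.
\end{proof}

\subsection{From the mark to ergodicity}

\begin{lemma}\label{ergodic}
Let $s>0$ and $t\ge0$, and let $F$ be Lipschitz. Then $\Lip(P_tF)\le\kappa(t)\Lip(F)$. If $F$ is also bounded, then
\begin{equation}\label{osc}
\osc(P_{s+t}F)\le24s\,\kappa(t)\Lip(F)+6Ne^{-s}\osc(F).
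\end{equation}
Moreover,
\begin{equation}\label{tv}
d_N(s+t+1)\le24Ns\,\kappa(t)+6Ne^{-s}.
\end{equation}
\end{lemma}

\begin{proof}
For smooth $F$, the first claim follows from Lemma \ref{derivative} and the positivity of $S_t$, changing one coordinate at a time. The general case follows by mollification. Hence $|P_tF(\eta)-P_tF(0)|$ is bounded both by $\kappa(t)\Lip(F)|\eta|$ and by $\osc(F)$. Applying $P_s$ and Lemma \ref{diameter} gives \eqref{osc}.

For \eqref{tv}, it suffices to show that $\Lip(P_1F)\le N$ for every measurable $F$ with $0\le F\le1$. Take $\xi,\xi'$ with the same leftmost particle, so that $\|\xi-\xi'\|_2\le\sqrt N|\eta-\eta'|$. Given $T_1$, the unsorted positions just before time $T'=T_1\wedge1$ are Gaussian vectors, at total variation distance at most $\|\xi-\xi'\|_2/\sqrt{4\pi T'}$. Since $\EE(T')^{-1/2}\le1+\sqrt{\pi N}\le\sqrt{4\pi N}$, the claim follows.
\end{proof}

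\section{Hydrodynamics on the time scale $\log^2N$}\label{sec:hydro}

From now on we subtract $2t$ from all positions at time $t$. This affects neither the spacings nor the genealogy. Since $(\partial_x^2-2\partial_x+1)e^x=0$, the many-to-one formula for a BBM started at $y$ takes the form
\begin{equation}\label{many}
\EE\sum_ze^{X_z(t)}\Psi\big((X_z(s))_{s\le t}\big)=e^y\,\EE\Psi\big((y+\beta_s)_{s\le t}\big).
\end{equation}
Here $z$ runs over the particles at time $t$, $X_z$ is the line of $z$, and $\beta$ is a Brownian motion without drift.

We give mass $e^x/N$ to a particle at $x$, and we put
\[
W_t(f)=\frac1N\sum_{k=1}^Ne^{\xi_t[k]}f(\xi_t[k]),\qquad W_t(J)=W_t({\bf 1}_J),\qquad W_t=W_t(\R).
\]
The same sum restricted to the red particles is $W^j_t(f)$, with $W^0_t(f)=W_t(f)$. We write $m$ and $m^j$ for the measures $W_0(\cdot)$ and $W_0^j(\cdot)$. A configuration is \emph{centered} if $m$ is a probability measure. Each configuration has exactly one centered translate.

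Let $\varphi(y)=\sin(\pi y/L)$ and $\chi(y)=\cos(\pi y/L)$ on $[0,L]$, both extended by continuity as constants on each side. We call a configuration \emph{spread} if its centered translate satisfies
\[
m(\varphi)\ge L^{-1/5}.
\]
Finally, we fix $\delta\in(0,1/10]$ and set $r=L^\delta$. Note that $e^{-r}$ is smaller than every power of $L$ for large $N$.

\subsection{Comparison with killed branching Brownian motion}

\begin{lemma}\label{basic}
Let $\xi$ be centered, and let $\cE_t=\{\sup_{s\le t}W_s\le e^r\}$.
\begin{enumerate}[(i)]
\item $\PP_\xi(\cE_t^c)\le e^{-r}$. On $\cE_t$ and up to time $t$, all alive particles are below $L+r$, and every particle of the BBM whose line has stayed above $r$ is alive.
\item For $v>0$, the alive particles at time $t$ whose line has visited $(-\infty,-v]$ have expected total mass at most $(1+t)e^{-v}$.
\item Start a BBM at $y$ and kill it outside an interval with right endpoint $b$. For $0\le f\le1$, the sum $\sum_ze^{X_z(t)}f(X_z(t))$ has second moment at most $(1+2t)e^{b+y}$.
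\end{enumerate}
\end{lemma}

\begin{proof}
(i) The total mass of the BBM is a martingale, and removals decrease $W$. So $W$ is a nonnegative supermartingale, which gives the first claim. The other two follow from $e^{\xi_s[1]}\le W_s$ and $e^{\xi_s[N]}<NW_s$, because removals take place at the leftmost position.

(ii) Give the alive particles whose line has visited $(-\infty,-v]$ their usual mass, and give mass $e^{-v}/N$ to each of the other alive particles. The total is at most $e^{-v}$ at time zero, and it does not jump when a particle reaches $-v$. The first group contributes a nonpositive drift. The second has at most $N$ members, so it contributes a drift of at most $e^{-v}$.

(iii) Decompose over the time of the last common ancestor of a pair of particles. By \eqref{many}, the second moment is at most $\EE\sum_ze^{2X_z(t)}+2\int_0^t\EE\sum_ze^{2X_z(s)}ds$, where the sums run over surviving particles. Each of these expectations is at most $e^{b+y}$.
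\end{proof}

\subsection{The profile of the mass}
Let $H_t$ be the heat semigroup killed outside $(0,L)$. We write
\[
t=\tau L^2,\qquad q=e^{-3\pi^2\tau},\qquad\langle f\rangle=\frac1L\int\varphi f,\qquad[f]=\frac1L\int_{-r}^{L+r}f .
\]
We have $\sin2x=2\sin x\cos x$ and $|\sin nx|\le n|\sin x|$. So for $\tau\ge1$ and $f\ge0$, the eigenfunction expansion gives
\begin{equation}\label{expansion}
m^j(H_tf)=2e^{-\pi^2\tau}\Big(m^j(\varphi)\langle f\rangle+4q\,m^j(\varphi\chi)\langle\chi f\rangle+O\big(q^2m(\varphi)\langle f\rangle\big)\Big),
\end{equation}
with an absolute constant, and also
\begin{equation}\label{lowerH}
m(H_tf)\ge e^{-\pi^2\tau}m(\varphi)\langle f\rangle .
\end{equation}

\begin{proposition}\label{profile}
Let $\xi$ be centered and spread, $0\le j<N$ and $1\le\tau\le\log L$. Let $0\le f\le1$ satisfy $\langle f\rangle\ge L^{-2}$. Then, for large $N$,
\[
\EE_\xi\big[\,|W^j_t(f)-m^j(H_tf)|\,;\cE_t\big]\le C\,\frac{r\log L}{L}\Big(\frac1{m(\varphi)}+\frac{[f]}{\langle f\rangle}\Big)\,m(H_tf).
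\]
\end{proposition}

\begin{proof}
{\em Step 1.} Two killed systems.

Let $H^v_t$ be the heat semigroup killed outside $I_v=(-v,L+v)$, and let $p^v_t$ be its kernel. Define $Z^v$ like $W^j_t(f)$, but summing over all red particles of the BBM, alive or not, whose line has stayed in $I_v$. By Lemma \ref{basic}(i), on $\cE_t$,
\[
Z^{-r}\le W^j_t(f)\le Z^r+V,
\]
where $V$ is the mass in Lemma \ref{basic}(ii) with $v=r$. By \eqref{many}, $\EE Z^v=m^j(H_t^vf)$. By Lemma \ref{basic}(iii), the variance of $Z^{-r}$ is at most $(1+2t)e^{-r}$. Since $H^{-r}_tf\le H_tf\le H^r_tf$, the expectation to be estimated is at most
\begin{equation}\label{twoterms}
2\,m(H^r_tf-H^{-r}_tf)+Cte^{-r/2}.
\end{equation}
By \eqref{lowerH}, $m(H_tf)\ge L^{-13}$, so the last term is negligible.

\medskip
\noindent{\em Step 2.} Dependence of the kernel on the interval.

For $|v|\le r$, put $L_v=L+2v$ and $\varphi_{n,v}(x)=\sin(n\pi(x+v)/L_v)\I{x\in I_v}$. Then
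\[
p^v_t(x,y)=\frac2{L_v}\sum_{n\ge1}e^{-n^2\pi^2t/L_v^2}\varphi_{n,v}(x)\varphi_{n,v}(y).
\]
As a function of $v$, $\varphi_{n,v}(x)$ is Lipschitz with constant $Cn/L$. Hence $|\varphi_{n,v}|\le n\varphi_{1,v}\le Cn(\varphi+r/L)$. Also $\sum_nn^4e^{-n^2\pi^2t/L_v^2}\le Ce^{-\pi^2\tau}$, because $\tau\ge1$ and $\tau r/L\le1$. Differentiating in $v$ and integrating from $-r$ to $r$, we obtain
\[
p^r_t(x,y)-p^{-r}_t(x,y)\le\frac{C\tau r}{L^2}\,e^{-\pi^2\tau}\Big(\varphi(x)+\varphi(y)+\frac rL\Big)\I{y\in I_r}.
\]
As $r/L\le m(\varphi)$, the first term in \eqref{twoterms} is at most $C\tau rL^{-1}e^{-\pi^2\tau}(m(\varphi)[f]+\langle f\rangle)$. We conclude with \eqref{lowerH}.
\end{proof}

A \emph{window} is an interval of length at least $L^{1/5}$ contained in $[L^{1/5},L-L^{1/5}]$. The red fraction of the mass in $J$ is $Q_t(J)=W^j_t(J)/W_t(J)$, with $0/0=0$. Note that
\begin{equation}\label{average}
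\begin{gathered}
\text{if $W_t(J)>0$, then $\EE[Q_t(J)\mid\xi_t]$ is a weighted average}\\
\text{of the values $h_t(k)$ for which $\xi_t[k]\in J$.}
\end{gathered}
\end{equation}
Put $w_i=e^{\xi[i]}\varphi(\xi[i])/(Nm(\varphi))$, so that $\sum_iw_i=1$, and define
\begin{equation}\label{Gamma}
\Gamma(\xi,j)=\sum_{i>j}\sum_{l\le j}w_iw_l\big(\chi(\xi[i])-\chi(\xi[l])\big).
\end{equation}
All the terms are nonpositive, and $|\Gamma|\le1$.

\begin{corollary}\label{window}
The following holds uniformly over centered spread $\xi$, $1\le j<N$, $1\le\tau\le\log L$, and $J$ equal to a window or to $\R$. We have $W_t(J)=(1+o_P(1))\,m(H_t{\bf 1}_J)$, so that $L^{-14}\le W_t(J)\le2$ with high probability. Moreover,
\[
Q_t(J)=\sum_{i>j}w_i+4q\,\Gamma(\xi,j)\frac{\langle\chi{\bf 1}_J\rangle}{\langle{\bf 1}_J\rangle}+O(q^2)+o_P(1),
\]
where the term $O(q^2)$ is deterministic and has an absolute constant.
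\end{corollary}

\begin{proof}
For such $J$ we have $\langle{\bf 1}_J\rangle\ge L^{-2}$ and $[{\bf 1}_J]/\langle{\bf 1}_J\rangle\le L^{4/5}$. The relative error in Proposition \ref{profile} is thus $O(rL^{-1/5}\log L)=o(1)$. Apply Markov's inequality, and expand $m^j(H_t{\bf 1}_J)/m(H_t{\bf 1}_J)$ with \eqref{expansion}.
\end{proof}

\subsection{Arbitrary initial conditions}
We now show that every configuration becomes spread before time $L^2$. The reason is that a configuration that is not spread loses mass quickly, while the total loss of mass is limited.

\begin{lemma}\label{mass}
Uniformly over centered $\xi$ and $t\in[2r,L^2]$, we have $W_t\ge e^{-12r}$ with high probability.
\end{lemma}

\begin{proof}
Let $n_y=\#\{i:\xi[i]\ge y\}$. Since $N=\int_{-\infty}^Le^yn_y\,dy$ and $n_y\le N$, for large $N$ there is $y\in[-1,L]$ with $n_ye^y\ge N/2L$. We claim that there are deterministic $t'\le2r$, $n'$ and $y'$ with
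\[
y'\ge2r,\qquad n'\ge e^r,\qquad n'e^{y'}\ge Ne^{-11r},
\]
such that, with high probability, at least $n'$ alive particles are in $[y',\infty)$ at time $t'$. There are three cases.
\begin{itemize}
\item If $y\ge2r$ and $n_y\ge e^r$, take $t'=0$, $y'=y$ and $n'=n_y$.
\item If $y<2r$, then $n_y\ge Ne^{-3r}$. A Brownian motion with drift $-2$ advances by $3r$ in time $r$ with probability at least $e^{-7r}$. By (G2) and Chebyshev's inequality, we can take $t'=r$, $y'=2r$ and $n'=\lceil Ne^{-11r}\rceil$.
\item If $y\ge2r$ and $n_y<e^r$, then $y\ge L-2r$. With high probability, the rightmost particle has more than $e^r$ descendants in the BBM at time $2r$, and by \eqref{displacement} their lines stay above $L-12r$. They are alive on $\cE_t$. Take $t'=2r$, $y'=L-12r$ and $n'=\lceil e^r\rceil$.
\end{itemize}

Choose $n'$ such particles. Keep those of their descendants in the BBM whose displacement since time $t'$ stays in $I=(r-y',\log n'-r/2)$. Let $\Sigma$ be the sum of the exponentials of these displacements at time $t$.

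The interval $I$ contains an interval of length $L/2$ that contains $(-1,1)$. Using the first eigenfunction of the latter, a Brownian motion started at zero stays in $I$ up to time $L^2$ with probability at least $c/L$. By \eqref{many} and Lemma \ref{basic}(iii),
\[
\EE\Sigma\ge cn'/L,\qquad\operatorname{Var}\Sigma\le(1+2L^2)(n')^2e^{-r/2}.
\]
So $\Sigma\ge cn'/2L$ with high probability. The lines that we kept stay above $r$, hence they are alive on $\cE_t$. This gives $W_t\ge e^{y'}\Sigma/N\ge e^{-12r}$.
\end{proof}

\begin{lemma}\label{burnin}
Let $u=L^{9/5}$ and $n=\lfloor L^{1/5}\rfloor$. Uniformly in $\xi$, with high probability one of the configurations $\xi_0,\xi_u,\dots,\xi_{(n-1)u}$ is spread.
\end{lemma}

\begin{proof}
Suppose first that $\xi$ is centered and not spread. A point $y\in I_r$ is within distance $r+L\varphi(y)$ of the boundary of $I_r$, so $H^r_u1(y)\le(r+L\varphi(y))/\sqrt{\pi u}$. By Lemma \ref{basic} and \eqref{many}, for large $N$,
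\begin{equation}\label{loss}
\EE_\xi[W_u;\cE_u]\le\frac{r+L^{4/5}}{\sqrt{\pi u}}+(1+u)e^{-r}\le L^{-1/10}.
\end{equation}

Now let $\xi$ be any centered configuration, and let $A$ be the event that none of the $n$ configurations is spread. Let $A'$ be the event that, for every $i<n$, we have $W_s\le e^rW_{iu}$ on $[iu,(i+1)u]$. Then $\PP(A')\ge1-ne^{-r}$. Centering at the times $iu$ and using \eqref{loss} and the Markov property, we get $\EE[W_{nu};A\cap A']\le L^{-n/10}$. Therefore
\[
\PP(A)\le ne^{-r}+\PP(W_{nu}<e^{-12r})+e^{12r}L^{-n/10}.
\]
This tends to zero, by Lemma \ref{mass} and because $r=o(n)$.
\end{proof}

\section{Relaxation time}\label{sec:relax}

Except in Section \ref{sec:mixing}, we take $\delta=1/10$.

\subsection{Contraction}

\begin{proposition}\label{contraction}
There is an absolute constant $C_0$ such that, for every $M\ge1$ and all $N$ large enough, $\kappa((M+3)L^2)\le C_0e^{-3\pi^2M}$.
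\end{proposition}

\begin{proof}
In the first three steps $\xi$ is centered and spread, $j$ is arbitrary, and all estimates are uniform in $(\xi,j)$. By Lemma \ref{speed}, there is a deterministic $T\in[(M+1)L^2,(M+2)L^2]$ such that
\begin{equation}\label{reduce}
S_T1(\xi,j)\le\PP(a_T(N)>j)-\PP(a_T(U)>j)+L^{-2}.
\end{equation}
So we have to compare the ancestry of the rightmost particle with that of a typical one. Put $\rho=L^{1/5}$ and $\ell=L^{2/5}$.

\medskip
\noindent{\em Step 1.} With high probability, $\xi_T[N]\ge0$ and $\xi_T[U]\ge-24\rho$.

The first bound follows from Corollary \ref{window}. The same corollary, applied to the window $[\rho,2\rho]$, shows that with high probability there are at least $n=\lceil Ne^{-3\rho}\rceil$ alive particles above zero at time $T-4\rho$. For each of $n$ such particles, count its descendants in the BBM at time $T$ whose line stays above $-12\rho$ during $[T-4\rho,T]$. These counts are conditionally independent, with means at least $e^{4\rho}/2$ and second moments at most $2e^{8\rho}$. So their sum exceeds $N$ with high probability.

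In that case one of these lines has been removed. Hence the first time after $T-4\rho$ at which $\xi_t[1]\ge-12\rho$ is at most $T$. A Brownian motion with drift $-2$ drops by $12\rho$ within time $4\rho$ with probability at most $e^{-\rho}$. The strong Markov property and (G2) give the second bound.

\medskip
\noindent{\em Step 2.} Time spent by the two lines near the ends of the strip.

Let $A^+_t$ and $A^-_t$ be the positions at time $t$ of the ancestors of the particles with ranks $N$ and $U$ at time $T$. We claim that, with high probability,
\begin{equation}\label{occupation}
\int_0^T\I{A_t^+>L-\ell}\,dt\le L^{19/10},\qquad\int_0^T\I{A_t^-<\ell}\,dt\le L^{19/10}.
\end{equation}
From any starting point, a Brownian motion killed at $-\ell$ spends a mean time of at most $2\ell^2$ in $(-\ell,\ell)$. By Markov's inequality and the strong Markov property, this time exceeds $L^{19/10}$ with probability at most $2\cdot2^{-L^{11/10}/4}$, which is less than $N^{-2}$ for large $N$. The same holds for the time spent above $L-\ell$ before reaching $L+\ell$.

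On $\cE_T$ the path $A^+$ stays below $L+\ell$. A particle in $[0,\infty)$ has mass at least $1/N$. So, by Step 1 and \eqref{many}, the first inequality in \eqref{occupation} fails with probability at most $o(1)+N\cdot N^{-2}$.

Next, consider the alive particles at time $T$ whose line has spent more than $L^{19/10}$ below $\ell$. By Lemma \ref{basic}(ii) with $v=\ell$ and by \eqref{many}, their expected mass is at most $(1+T)e^{-\ell}+N^{-2}$. By Step 1, the second inequality fails with probability at most
\[
o(1)+e^{24\rho}\big((1+T)e^{-\ell}+N^{-2}\big)=o(1).
\]

\medskip
\noindent{\em Step 3.} Comparison of the colors.

Let $J_-=[\ell/2,\ell)$ and $J_+=(L-\ell,L-\ell/2]$, and take $t\in[ML^2,(M+1)L^2]$. Given $\xi_t$, the maps $a_t$ and $a_{t,T}$ are independent. Hence
\[
\PP(a_T(N)>j)=\EE\,h_t(a_{t,T}(N)),\qquad\PP(a_T(U)>j)=\EE\,h_t(a_{t,T}(U)).
\]
We now use the monotonicity of $h_t$ and \eqref{average}. If $A^+_t\le L-\ell$ and $J_+$ is occupied, then $h_t(a_{t,T}(N))\le\EE[Q_t(J_+)\mid\xi_t]$. If $A_t^-\ge\ell$, then $h_t(a_{t,T}(U))\ge\EE[Q_t(J_-)\mid\xi_t]$. Since $J_+$ is occupied with high probability, \eqref{reduce} gives
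\[
S_T1(\xi,j)\le\EE Q_t(J_+)-\EE Q_t(J_-)+\PP(A^+_t>L-\ell)+\PP(A^-_t<\ell)+o(1).
\]
By Corollary \ref{window}, the difference of the expectations is at most $C_1e^{-3\pi^2M}+o(1)$, with $C_1$ absolute. Average over $t$. By \eqref{occupation}, the two probabilities contribute $o(1)$. As $T\le(M+2)L^2$, we obtain
\begin{equation}\label{spreadbound}
S_{(M+2)L^2}1(\xi,j)\le C_1e^{-3\pi^2M}+o(1)\qquad\text{for spread }\xi .
\end{equation}

\medskip
\noindent{\em Step 4.} General $\xi$.

Take $u$ and $n$ from Lemma \ref{burnin}, so that $nu\le L^2$. Run the killed Markov chain with kernel $S_u$, and stop it at the first of the steps $0,\dots,n-1$ at which the configuration is spread. By \eqref{subMarkov} and Lemma \ref{burnin}, it survives these steps without being stopped with probability $o(1)$. If it is stopped, a time of at least $(M+2)L^2$ remains, and \eqref{spreadbound} applies. This proves the proposition with $C_0=C_1+1$.
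\end{proof}

\begin{proof}[Proof of Theorem \ref{finite} (1) and (2)]
Choose $M$ such that $C_0e^{-3\pi^2M}\le e^{-(3\pi^2-\varepsilon/3)(M+3)}$. Since $\kappa$ is submultiplicative and bounded by one, for large $N$ we get
\begin{equation}\label{kappa}
\kappa(t)\le Ce^{-(3\pi^2-\varepsilon/3)t/L^2},\qquad t\ge0 .
\end{equation}
Part (1) follows from Lemma \ref{ergodic} and Kantorovich duality.

Part (2) is trivial for $t\le2$. For $t>2$, we use \eqref{tv} with $s=t/L$:
\[
d_N(t)\le24Ns\,\kappa(t-s-1)+6Ne^{-s}.
\]
We have $s\le CLe^{\varepsilon t/3L^2}$. For large $N$, we also have $\kappa(t-s-1)\le Ce^{-(3\pi^2-2\varepsilon/3)t/L^2}$ and $e^{-s}\le e^{-3\pi^2t/L^2}$. This gives (2).
\end{proof}

\subsection{Optimality of the rate}

\begin{proof}[Proof of Theorem \ref{main}]
{\em Lower bound.} Theorem \ref{finite}(2) gives $\liminf\lambda_NL^2\ge3\pi^2$.

\medskip
\noindent{\em Upper bound.} We exhibit a set of states to which the mark keeps returning. Let $\mathcal N$ be the set of pairs $(\xi,j)$ with the following property. Once $\xi$ is centered, the particles of rank at most $j$ in $[L/8,L/4]$ have total mass at least $1/50$, and so do the particles of rank larger than $j$ in $[3L/4,7L/8]$. For large $N$ such a $\xi$ is spread, and by \eqref{Gamma},
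\[
\Gamma(\xi,j)\le-c_0,\qquad c_0:=\sqrt2\,\big(\sin(\pi/8)/50\big)^2 .
\]
Let $T=ML^2$ and $q=e^{-3\pi^2M}$. We claim that, if $M$ is large and $N\ge N_0(M)$, then
\begin{equation}\label{return}
S_T{\bf 1}_{\mathcal N}\ge c_0q\quad\text{on }\mathcal N .
\end{equation}

Take $(\xi,j)\in\mathcal N$ with $\xi$ centered, and consider the windows
\[
J_1=[\tfrac L7,\tfrac L5],\quad J_2=[\tfrac L4,\tfrac L3],\quad J_3=[\tfrac{2L}3,\tfrac{3L}4],\quad J_4=[\tfrac{4L}5,\tfrac{6L}7].
\]
Let $G$ be the event that the four windows are occupied at time $T$, that $|\log W_T|\le\sqrt L$, and that $W_T(J_i)\ge W_T/50$ for $i=1,4$. It depends only on $\xi_T$. For $i=1,4$, we have $\langle{\bf 1}_{J_i}\rangle/\langle1\rangle=(\cos\frac\pi7-\cos\frac\pi5)/2>1/25$. So, by Corollary \ref{window} and \eqref{expansion}, $G$ has high probability when $M$ is large.

On $G$, let $k_-$ be the largest rank in $J_1$ and $k_+$ the smallest rank in $J_4$. Centering shifts $\xi_T$ by at most $\sqrt L$. Hence $(\xi_T,k)\in\mathcal N$ whenever $k_-\le k<k_+$. By \eqref{S}, Lemma \ref{positive} and \eqref{average},
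\[
S_T{\bf 1}_{\mathcal N}(\xi,j)\ge\EE[h_T(k_+)-h_T(k_-);G]\ge\EE[Q_T(J_3)-Q_T(J_2);G].
\]
Since $\chi\ge1/2$ on $J_2$ and $\chi\le-1/2$ on $J_3$, Corollary \ref{window} shows that the right side is at least $4c_0q-O(q^2)-o(1)$. This proves \eqref{return}. By iteration, $S_{nT}1\ge(c_0q)^n$ on $\mathcal N$ for every $n\ge1$.

Now put $\lceil N^{4/5}\rceil$ particles at $L/5$, $\lceil N^{1/5}\rceil$ particles at $4L/5$, and the others at $-L$. Let $\eta$ be the spacings, and let $j=N-\lceil N^{1/5}\rceil$. For large $N$, $(\eta+ve_j,j)\in\mathcal N$ for all $v\in[0,1]$. Apply Lemma \ref{derivative} to $F(\eta)=\sum_k\eta(k)$, at time $t=nT$:
\[
(c_0q)^n\le P_tF(\eta+e_j)-P_tF(\eta)\le t^2\,\bar d_N(t)+\EE_{\eta+e_j}\big(|\eta_t|-t^2\big)_+ .
\]
By \eqref{displacement}, for fixed $N$ the last term is $o(e^{-t^2})$ as $t\to\infty$. Therefore
\[
\lambda_NL^2\le3\pi^2+\frac{|\log c_0|}M\qquad\text{for }N\ge N_0(M).
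\]
Since $M$ is arbitrarily large, the theorem follows.
\end{proof}

\subsection{Mixing time}\label{sec:mixing}

\begin{proof}[Proof of Theorem \ref{finite} (3)]
Let $t=\tau L^2$ with $\tau=(1-\varepsilon)\log L/3\pi^2$, so that $q=L^{-1+\varepsilon}$. Take $\delta=\min\{\varepsilon/2,1/10\}$, so that $r\log L/L=o(q)$. Let $\Theta(\eta)$ be the value of $m(\chi)$ for the centered configuration with spacings $\eta$.

Fix $\gamma\in(0,1)$. Start with $\lceil N^{1-\gamma}\rceil$ particles at $\gamma L$ and the others at $-L$. Centering shifts this configuration by $o(1)$. After that, $m(\varphi)\to\sin\pi\gamma$ and $m(\varphi\chi)/m(\varphi)\to\cos\pi\gamma$.

Apply Proposition \ref{profile} and \eqref{expansion} to $f=1$ and to $f=(1+\chi)/2$. Since $\langle\chi\rangle=0$ and $\langle\chi^2\rangle=\langle1\rangle/3$, we obtain
\[
\frac{W_t(\chi)}{W_t}=q\Big(\frac43\cos\pi\gamma+o_P(1)\Big).
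\]
The function $\chi$ is $\pi/L$-Lipschitz, and $|\log W_t|\le14\log L$ with high probability. So $\Theta(\eta_t)$ differs from this ratio by $O(\log L/L)=o(q)$ with high probability. Thus $\Theta(\eta_t)/q\to\frac43\cos\pi\gamma$ in probability.

Taking $n$ different values of $\gamma$, we find $n$ initial conditions and $n$ disjoint sets, such that $\eta_t$ lies with high probability in the $i$-th set when started from the $i$-th condition. One of the sets has $\nu^N$-measure at most $1/n$. Hence $\liminf_Nd_N(t)\ge1-1/n$ for every $n$.
\end{proof}

\subsection{Fluctuations of the front}

\begin{proof}[Proof of Corollary \ref{levy}]
Fix $s_1,\dots,s_n\ge0$ and a bounded Lipschitz function $\Psi$ on $\R^n$. Define
\[
F_N(\eta)=\EE_\eta\Psi\big((Y^N_{s_iL^3}-Y^N_0)_{i\le n}\big).
\]
By (G1), the functions $F_N$ are bounded and Lipschitz uniformly in $N$. Use \eqref{osc} with $s=2L$, together with \eqref{kappa}. Since $P_tF_N$ has mean $\nu^N(F_N)$ under $\nu^N$, we get
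\begin{equation}\label{forget}
\sup_{t\ge L^2\log L}\ \sup_\eta|P_tF_N(\eta)-\nu^N(F_N)|\le CL\,\kappa(L^2\log L-2L)+\frac CN\longrightarrow0 .
\end{equation}
Start from Maillard's initial law and take $t=L^3$. By his theorem and the stationarity of the increments of $\mathcal L$, the mean of $P_tF_N$ converges to $\EE\Psi((\mathcal L_{2s_i})_{i\le n})$. By \eqref{forget}, $\nu^N(F_N)$ has the same limit, which is the statement for the stationary process. A second use of \eqref{forget}, with $t=t_N$, gives the statement for arbitrary initial conditions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} S. Banerjee and B. Brown, Dimension-free local convergence and perturbations for reflected Brownian motions, \emph{Ann. Appl. Probab.} 33 (2023).

\bibitem{BG} J. B\'erard and J.-B. Gou\'er\'e, Brunet--Derrida behavior of branching-selection particle systems on the line, \emph{Comm. Math. Phys.} 298 (2010), 323--342.

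\bibitem{BBS} J. Berestycki, N. Berestycki and J. Schweinsberg, The genealogy of branching Brownian motion with absorption, \emph{Ann. Probab.} 41 (2013), 527--618.

\bibitem{BBP} J. Berestycki, \'E. Brunet and S. Penington, Global existence for a free boundary problem of Fisher--KPP type, \emph{Nonlinearity} 32 (2019).

\bibitem{BT} J. Berestycki and O. Tough, Selection principle for the $N$-BBM, arXiv:2407.05792.

\bibitem{BCDFLS} M. Bramson, P. Calderoni, A. De Masi, P. Ferrari, J. Lebowitz and R. Schonmann, Microscopic selection principle for a diffusion-reaction equation, \emph{J. Stat. Phys.} 45 (1986), 905--920.

\bibitem{BD} \'E. Brunet and B. Derrida, Shift in the velocity of a front due to a cutoff, \emph{Phys. Rev. E} 56 (1997), 2597--2604.

\bibitem{BDMM} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier, Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts, \emph{Phys. Rev. E} 73 (2006), 056126.

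\bibitem{CJ} D. Chafa\"i and A. Joulin, Intertwining and commutation relations for birth--death processes, \emph{Bernoulli} 19 (2013).

\bibitem{DFPS} A. De Masi, P. A. Ferrari, E. Presutti and N. Soprano-Loto, Hydrodynamics of the $N$-BBM process, in \emph{Stochastic Dynamics Out of Equilibrium}, Springer, 2019.

\bibitem{DR} R. Durrett and D. Remenik, Brunet--Derrida particle systems, free boundary problems and Wiener--Hopf equations, \emph{Ann. Probab.} 39 (2011), 2043--2078.

\bibitem{GJM} P. Groisman, M. Jonckheere and J. Mart\'inez, F-KPP scaling limit and selection principle for a Brunet--Derrida type particle system, \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 17 (2020).

\bibitem{K} S. Karlin, \emph{Total Positivity}, Stanford University Press, 1968.

\bibitem{M} P. Maillard, Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection, \emph{Probab. Theory Related Fields} 166 (2016), 1061--1173; arXiv:1304.0562.

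\bibitem{Me} J. Mercer, Branching Brownian motion with rank-based selection and reaction-diffusion equations, arXiv:2605.04860.

\bibitem{PvS} D. Panja and W. van Saarloos, Weakly pushed nature of ``pulled'' fronts with a cutoff, \emph{Phys. Rev. E} 65 (2002), 057202.

\end{thebibliography}

\end{document}
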